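\documentclass[10pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{sketch}{Sketch of main result}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uchi}{\underline{\chi}}
\newcommand{\ual}{\underline{\alpha}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ueta}{\underline{\eta}}
\newcommand{\urho}{\underline{\rho}}
\newcommand{\uP}{\underline{P}}
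\newcommand{\uQ}{\underline{Q}}
\newcommand{\uU}{\underline{U}}
\newcommand{\uk}{\underline{k}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Mm}{\mathrm{Mm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}

\title{Extremal surfaces of least area in a five-dimensional spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The covariant holographic entropy formula is stated in terms of a spacelike surface of codimension two whose mean curvature vector vanishes. Such a surface is a saddle point of the area, and the maximin arguments for its existence take its regularity for granted. We solve the existence problem for closed surfaces in a five-dimensional spacetime. Assuming the null energy condition and suitable barriers, we show that every nontrivial homology class given by boundary components contains a smooth, embedded, acausal extremal surface whose area is the maximin value. It has the least area among the extremal surfaces of its class. No symmetry, smallness or genericity is assumed, so vacuum spacetimes are included. The main tool is an $L^2$ curvature estimate that is invariant under boosts of the null normals.
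\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec 1}
\noindent
The bifurcation sphere of the Schwarzschild spacetime is marginally trapped in both of its null normal directions. Surfaces with this property are the Lorentzian counterparts of minimal hypersurfaces.

\begin{definition}
A spacelike submanifold of codimension two in a spacetime is called an extremal surface, if both of its null expansions vanish identically.
\end{definition}

In 2006, Ryu and Takayanagi \cite{RT} proposed that the entropy of a static holographic state is given by the area of a minimal surface. In 2007, Hubeny, Rangamani and Takayanagi \cite{HRT} extended the proposal to dynamical spacetimes. The minimal surface is replaced by the extremal surface of least area in a homology class, now called the HRT surface. Field theories in four dimensions correspond to spacetimes of dimension five.

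The direct method does not produce an HRT surface, because oscillations in space increase the area and oscillations in time decrease it. Wall \cite{Wa} proposed to minimise the area in each achronal slice and then to maximise over the slices. Versions in which the boundary of the slices is fixed are due to Sanches and Weinberg \cite{SW} and to Marolf, Wall and Wang \cite{MWW}, and a dual formulation is due to Headrick and Hubeny \cite{HH}. These are the closest works to ours. The maximin arguments obtain a surface by compactness in a very weak topology, and then treat it as if its null expansions were defined. The introduction of \cite{Wa} is explicit about this point, and \cite{MWW} also assumes a generic condition and a stability property. The difficulty is that the maximising slice is only Lipschitz and may be null, so the regularity theory of minimal hypersurfaces does not apply in it.

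For a single equation the situation is much better. Hypersurfaces of prescribed mean curvature exist between barriers \cite{Ge}, \cite{Ba}, and so do marginally outer trapped surfaces in a given slice \cite{AM}, \cite{Ei}. Le \cite{Le} found a marginally trapped surface in each nearly spherically symmetric incoming null hypersurface of a perturbed Schwarzschild spacetime. An extremal surface has to satisfy two coupled equations. We know of no published theorem which gives a smooth solution in five dimensions without symmetry or smallness.

\begin{sketch}
Let $V$ be a compact domain with untrapped boundary in a Cauchy hypersurface of a five-dimensional spacetime satisfying the null energy condition. Suppose that the domain of dependence of $V$ is compact, or is cut off by contracting barriers. Then every nonempty proper union of components of $\partial V$ is homologous to a smooth closed extremal surface of least area, and this area equals the maximin value.
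\end{sketch}

The assumptions are listed in definition \ref{def 2.1}, and the precise statement is theorem \ref{thm main} in section \ref{sec 8}. The example to keep in mind is a wormhole with several asymptotic regions, cut off at large radius. We do not treat surfaces anchored to the boundary of a subregion, or spacetimes of dimension six and higher.

Our starting point is the structure which underlies \cite{Le}, and which appears earlier in \cite{AMS}, \cite{KLR}. When a surface moves inside its incoming null hypersurface, its outgoing expansion is a scalar elliptic operator of its position. When it moves inside its outgoing null hypersurface, the same expansion obeys Raychaudhuri's equation. We use this for both families of null hypersurfaces at once. The system then splits into two scalar equations, whose coupling has a good sign by the null energy condition. For the linearised extremal surface equation this sign was exploited in \cite{EF}. The proof has the following parts.
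\begin{enumerate}[label=\roman*.]
\item \emph{A Dirichlet problem in $M\times\R$, in sections \ref{sec 3} and \ref{sec 4}.} We solve simultaneously for a slice and for a minimal graph $\Gamma$ over it. The boundary values are constants, which will be taken far apart. This is a version in codimension two of the theorem of Jenkins and Serrin \cite{JS}. The use of an extra dimension goes back to the work on Jang's equation \cite{SY2}, \cite{AM}, \cite{Ei}.

\item \emph{Estimate of the boost, in section \ref{sec 5}.} A function $w$ measures how close the tangent plane of $\Gamma$ is to being null. We bound it in $L^2$ by combining a Bochner formula with the stability inequality, in the manner of \cite{SY1}. The errors are of the critical size $w^2$. We remove them by measuring the null normals with a quantity conserved along null geodesics.

\item \emph{Estimate of the null second fundamental forms, in section \ref{sec 6}.} We bound $|\chi||\uchi|$ in $L^2$ by the method of Schoen, Simon and Yau \cite{SSY}, with truncated test functions as in \cite{Be}. The truncation level is chosen so that the slice is allowed to become null.

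\item \emph{Pointwise estimate and passage to the limit, in sections \ref{sec 7} and \ref{sec 8}.} Since $\Gamma$ has dimension four, the above integrals are scale invariant. We prove a small energy estimate of the type in \cite{CS}. Suitable level sets of $\Gamma$ then converge smoothly to the extremal surface.
\end{enumerate}

One feature shapes all of the estimates. The slices have no uniform regularity, and in vacuum nothing prevents their normals from becoming arbitrarily boosted along the surface. For this reason the quantities that we finally bound are products of a factor attached to one null normal and a factor attached to the other.

\section{Slices and the maximin area}\label{sec 2}
In this section we state the assumptions, and prove the easy inequality between the maximin value and the area of an extremal surface.

Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension five, and $\cC$ a smooth spacelike Cauchy hypersurface. By \cite[theorem 1.2]{BS} we can write
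\[
M=\R\times\cC,\qquad g=-N^2dt^2+g_t,\qquad \cC=\{t=0\}.
\]
Let $\pi:M\to\cC$ be the projection and $D$ the Levi-Civita connection. The second fundamental form of a spacelike submanifold in the direction of a normal $k$ is $g(D_\cdot k,\cdot)$, and its trace is the expansion $\theta(k)$. Surfaces in $M$ have dimension three, and we call their volume the area. We write $J=J^+\cup J^-$. The domain of dependence of a compact set $V\subset\cC$ is the closed set $D(V)=\{p: J(p)\cap\cC\subset V\}$.

\begin{definition}\label{def 2.1}
A compact connected domain $V\subset\cC$ with smooth nonempty boundary is called admissible, if the following hold.
\begin{enumerate}[label=\alph*.]
\item $\Ric(k,k)\geq0$ for all null vectors $k$.
\item The future and the past null normal of $\partial V$ which point into $V$ both have negative expansion.
\item There are smooth spacelike graphs $\{t=\tau_\pm\}$ over $V$, with $\tau_-<0<\tau_+$, whose second fundamental forms $K_\pm$ in the future direction satisfy $\pm\tr_\Pi K_\pm<0$ for every tangent $3$-plane $\Pi$ at a point of $D(V)$.
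\end{enumerate}
\end{definition}

If $D(V)$ is compact, then c.\ holds trivially with large constants $\tau_\pm$. Otherwise it is the type of barrier that Kasner singularities provide in \cite{Wa}. Some such condition is needed, as the examples in \cite{FMW} show.

Fix an admissible $V$, and put $\cK=[\min\tau_-,\max\tau_+]\times V$. Unless stated otherwise, the positive constants $c,C$ and those in $O(\cdot)$ depend only on these data.

A \emph{slice} is a smooth spacelike graph $\cS=\{t=\tau\}$ over $V$ with $\tau=0$ on $\partial V$. When $\tau$ is extended by zero, a future causal curve can cross the graph only upwards. Hence the extension is an acausal Cauchy hypersurface, and $\cS\subset D(V)$.

\begin{definition}
Let $\cY$ be a union of components of $\partial V$. Denote by $m(\cS,\cY)$ the infimum of the areas of the Lipschitz cycles in $\cS$ homologous to $\cY$ modulo $2$. The maximin area is
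\[
\Mm(\cY)=\sup_{\cS}m(\cS,\cY).
\]
A closed embedded surface $\Sigma$, possibly disconnected, is called homologous to $\cY$, if it lies in the interior of a slice and $\Sigma\cup\cY$ bounds a compact region of that slice.
\end{definition}

We shall use two known facts, valid in any dimension. Let $S_1,S_2$ be spacelike submanifolds of codimension two with $S_2\cap I^+(S_1)=\emptyset$. Suppose that a future causal curve runs from an interior point of $S_1$ to a different, interior point of $S_2$.
\begin{enumerate}[label=(C\arabic*)]
\item The curve is a null geodesic normal to both, with no focal point in its interior \cite[theorem 10.51]{O}. So near its midpoint the neighbouring normal geodesics form smooth null hypersurfaces $\mathcal H_1,\mathcal H_2$, with $\mathcal H_1$ on the future side of $\mathcal H_2$. At the midpoint their expansions satisfy $\theta_1\geq\theta_2$.
\item If $\theta_1\leq0\leq\theta_2$ near the midpoint, then $\mathcal H_1=\mathcal H_2$ near it \cite[theorem II.1]{Ga}.
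\end{enumerate}

The next lemma is the focusing argument of \cite[theorem 3]{Wa}.

\begin{lemma}\label{lem focus}
Every extremal surface $\Sigma$ homologous to $\cY$ satisfies $|\Sigma|\geq\Mm(\cY)$.
\end{lemma}
\begin{proof}
Let $\Sigma\cup\cY=\partial\Omega$ in the slice $\cS$, and let $\Omega^c$ be the closure of $\cS\setminus\Omega$. Given another slice $\cS'$, let $\Omega'$ be the set of its interior points that lie in $J^+(\Omega)$ or in $J^-(\cS)\setminus J^-(\Omega^c)$. This set contains a collar of $\cY$ and avoids a collar of $\partial V\setminus\cY$.

Each boundary point of $\Omega'$ in the interior of $\cS'$ lies on a null geodesic tangent to the future outward null normal of $\Sigma$, with no focal point strictly between it and $\Sigma$. These geodesics define a smooth map $\Sigma\to\cS'$. Their expansion vanishes on $\Sigma$. By Raychaudhuri's equation the Jacobian of the map is at most $1$ at the points in question, in both time directions. Thus $\Omega'$ has relative perimeter at most $|\Sigma|$. Smooth approximation of $\Omega'$ gives $m(\cS',\cY)\leq|\Sigma|$.
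\end{proof}

\section{Formulae for graphs in the product spacetime}\label{sec 3}
In this section we introduce the approximating equation, and derive the scalar equations attached to each null normal.

\subsection{The approximating equation}
Let $\hat M=M\times\R$ carry the metric $g+dz^2$, which we also denote by $g$. The vector field $Z=\partial_z$ is parallel. We write $|\cdot|_E$ for the norm of $N^2dt^2+g_t+dz^2$. For null vectors $k$ of $\hat M$ over $\cK$,
\begin{equation}\label{eq finsler}
\Ric(k,k)\geq-C\,dz(k)^2 .
\end{equation}
Indeed, a vector $Y\in TM$ with $|Y|_E=1$ is within distance $C|g(Y,Y)|$ of the null cone, so $\Ric(Y,Y)\geq-C|g(Y,Y)|$. We apply this to the $M$-component of $k$.

Let $H$ be the mean curvature of $\cC$ in the future direction. Put $h=H\circ\pi+\Lambda t$, with a constant $\Lambda$ so large that $\pm h\geq0$ on $\{t=\tau_\pm\}$ and
\begin{equation}\label{eq hmono}
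\Ric(k,k)+|dz(k)|\,k(h)\geq0\quad\text{for all future null $k$ over $\cK$}.
\end{equation}
This is possible by \eqref{eq finsler}, because $|k|_E\leq C\,dt(k)$.

\begin{definition}
Let $\cS=\{t=\tau\}$ be a slice with $\tau_-\leq\tau\leq\tau_+$, and let $\Gamma\subset\cS\times\R$ be the graph of a smooth function $\zeta$. We call $\Gamma$ an $h$-graph, if
\begin{equation}\label{eq main}
\theta(k)=h\,|dz(k)|\quad\text{for every future null normal $k$ of $\Gamma$}.
\end{equation}
\end{definition}

Let $n$ be the future unit normal of $\cS$, and $\nu$ the upward unit normal of $\Gamma$ in $\cS\times\R$. Put
\[
f=dz(\nu)\in(0,1],\qquad v=dt(n)\geq c .
\]
Equation \eqref{eq main} says that $\theta(\nu)=0$ and $\theta(n)=hf$. Equivalently, the mean curvature vector is $hfn$. In coordinates on $V$ it takes the form
\begin{equation}\label{eq system}
\gamma^{ij}\partial_i\partial_j(\tau,\zeta)=F(x,\tau,\partial\tau,\partial\zeta),
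\end{equation}
where $\gamma$ is the induced metric. The coefficients are smooth as long as $\cS$ is spacelike. If $\Sigma\subset M$ is extremal, then the cylinder $\Sigma\times\R$ also satisfies \eqref{eq main}.

\subsection{Null frames}
Let $\Gamma$ be an $h$-graph, with connection $\nabla$, Laplacian $\Delta$ and orthonormal tangent frame $e_1,\dots,e_4$. Let $L,\uL$ be positive multiples of $n+\nu$, $n-\nu$ with $g(L,\uL)=-2$. Define $\chi,\uchi,\omega$ by
\[
D_iL=\chi_{ij}e_j+\omega_iL,\qquad D_i\uL=\uchi_{ij}e_j-\omega_i\uL ,
\]
so that $(D_ie_j)^\perp=\frac12(\chi_{ij}\uL+\uchi_{ij}L)$. Introduce
\[
P=|\chi|,\quad \uP=|\uchi|,\qquad \alpha=dt(L),\quad\ual=dt(\uL),\qquad a=dz(L),\quad\ua=-dz(\uL).
\]
The last four functions are positive, and \eqref{eq main} reads $\tr\chi=ha$, $\tr\uchi=h\ua$. Every formula below has a conjugate, obtained by exchanging $L$ with $\uL$ and $z$ with $-z$.

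Under a boost $(L,\uL)\mapsto(\lambda L,\lambda^{-1}\uL)$ the quantities $\chi,\alpha,a$ are multiplied by $\lambda$. On such quantities we use the covariant derivative $\cD=\nabla-\omega$, and on their conjugates $\cD=\nabla+\omega$. We write $\cD^2=\cD_i\cD_i$. The one-forms
\[
\xi=\cD\alpha/\alpha,\qquad \eta=-\cD a/a
\]
do not depend on the null frame. They satisfy $\dv\xi=\cD^2\alpha/\alpha-|\xi|^2$ and $\dv\eta=|\eta|^2-\cD^2a/a$.

Decomposing $Dt$ and $Z$ into tangential and normal parts, we find
\begin{align}
\nabla t&=Dt+\tfrac12(\ual L+\alpha\uL),& \nabla z&=Z-\tfrac12(\ua L-a\uL),\label{eq grad}\\
\nabla^2t&=D^2t+\tfrac12(\ual\chi+\alpha\uchi),& \nabla^2z&=\tfrac12(a\uchi-\ua\chi).\label{eq hess}
\end{align}
In particular $a\ua=f^2=1-|\nabla z|^2$. The frame independent quantities to be estimated are
\[
w=\alpha\ual=N^{-2}+|\nabla t|^2\geq c,\qquad E=w+\ual P+\alpha\uP,\qquad \Theta=(P+\alpha)(\uP+\ual)=P\uP+E .
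\]

Put $\hat L=L/\alpha$, $\hat\uL=\uL/\ual$, $t_i=dt(e_i)$ and $\bar e_i=e_i-t_i\hat L$. The vectors $\bar e_i$ and $\hat L-\hat\uL$ are annihilated by $dt$, so their $E$-norms can be computed with $g$. We obtain
\begin{equation}\label{eq size}
|\hat L|_E\leq C,\quad|\bar e_i|_E=1,\quad|e_i|_E\leq C\sqrt w,\quad|\hat L-\hat\uL|_E=\frac2{\sqrt w},\quad \frac a\alpha+\frac\ua\ual\leq\frac2{\sqrt w}.
\end{equation}
Taking traces in \eqref{eq hess} gives $\Delta z=0$ and $|\Delta t|\leq Cw$. Hence $\Psi=\exp(\Lambda'(t-\min\tau_-))$, with a large constant $\Lambda'$, satisfies
\begin{equation}\label{eq convex}
\Delta\Psi\geq w-C,\qquad|\nabla\Psi|\leq C\sqrt w .
\end{equation}

Two null frames are distinguished. In the \emph{slice frame} $L=n+\nu$, so that $a=\ua=f$. There we write $\chi=B+A$ and $\uchi=B-A$. In the \emph{balanced frame} $\alpha=\ual=\sqrt w$. There we write $\chi'=B'+A'$ and $\uchi'=B'-A'$, so that $\chi'=\sqrt w\,\chi/\alpha$ in terms of any frame. Since $\chi\cdot\uchi$ is frame independent, we may define
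\begin{equation}\label{eq Xi}
\Xi=|A|^2+|B'|^2=|A'|^2+|B|^2 .
\end{equation}
Let $e=\nabla t/\sqrt w$, which has norm less than $1$. A trace-free symmetric $4\times4$ matrix $S$ has operator norm at most $\sqrt{3/4}\,|S|$, and the traces of $\chi',\uchi'$ are bounded by \eqref{eq size}. Therefore
\begin{equation}\label{eq op}
|\chi'e|^2\leq\tfrac45|\chi'|^2+C,\qquad|A'e|^2\leq\tfrac45|A'|^2+C .
\end{equation}

\subsection{Curvature terms}
A Lorentz transformation has singular values $\lambda,1,\dots,1,\lambda^{-1}$, so it stretches bivectors by at most $\lambda$. Consequently, in an orthonormal frame whose vectors have $E$-norm at most $\lambda$,
\begin{equation}\label{eq boost}
\text{the components of $R$ are $O(\lambda^2)$ and those of $DR$ are $O(\lambda^3)$}.
\end{equation}
Here $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$. The balanced frame has $\lambda\leq C\sqrt w$. Put
\[
T_{ijk}=g(R(e_i,e_j)L,e_k),\qquad\cR(Y)=\sum_ig(R(e_i,Y)L,e_i),\qquad\cR_0=\cR(\uL).
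\]
Then $\cR(L)=\Ric(L,L)$ and $\cR(Z)=0$. The function $\cR_0$ is frame independent and equal to its conjugate. We estimate in the balanced frame and multiply by $\alpha/\sqrt w$ where appropriate. This gives
\begin{equation}\label{eq T}
|\cR_0|\leq Cw,\qquad|T|\leq C\sqrt w\,\alpha,\qquad|\cD T|\leq C(w\alpha+wP+\alpha^2\uP)\leq CE(P+\alpha).
\end{equation}
The Codazzi equation and \eqref{eq main} give
\begin{equation}\label{eq codazzi}
\begin{gathered}
\cD_i\chi_{jk}-\cD_j\chi_{ik}=T_{ijk},\qquad\cD_i\chi_{ij}=\cD_j\tr\chi+\cR(e_j),\\
\cD\tr\chi=a\nabla h+h\,\chi(\nabla z)=O(\alpha+P).
\end{gathered}
\end{equation}

\subsection{Equations for the components of the null normals}

\begin{lemma}\label{lem eqs}
In any null frame,
\begin{gather}
\dv\eta=|\eta|^2+\frac{\ua}{2a}\big(P^2+\Ric(L,L)\big)-\tfrac12\chi\cdot\uchi-\tfrac12\cR_0-\nabla h\cdot\nabla z+h\,\eta\cdot\nabla z,\label{eq eta}\\
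\cD\alpha=\chi(\nabla t)+D^2t(\cdot,L),\qquad\cD^2\alpha=\tfrac12\ual P^2+\tfrac12\alpha\,\chi\cdot\uchi+O(w\alpha+wP).\label{eq alpha}
\end{gather}
Consequently $\xi=\chi'e+O(\sqrt w)$ and
\begin{equation}\label{eq xi}
\dv\xi=\tfrac12|\chi'|^2-|\chi'e|^2+\tfrac12\chi\cdot\uchi+O(w+\sqrt w|\chi'|).
\end{equation}
In the slice frame, $\eta=\omega-\nabla\log f$, $\ueta=-\omega-\nabla\log f$ and
\begin{equation}\label{eq jacobi}
-\Delta f/f\geq|A|^2+|\omega|^2+h\,\omega\cdot\nabla z-\tfrac12\cR_0-C .
\end{equation}
\end{lemma}
\begin{proof}
We have $\cD a=\chi(\nabla z)$. Take the divergence and use \eqref{eq hess} and \eqref{eq codazzi}. By \eqref{eq grad}, $\cR(\nabla z)=\frac12(a\cR_0-\ua\,\Ric(L,L))$. This gives \eqref{eq eta}. The same computation for $t$ gives \eqref{eq alpha}, because the divergence of $D^2t(\cdot,L)$ is $O(w\alpha+wP)$ by \eqref{eq size}. Equation \eqref{eq xi} restates \eqref{eq alpha}. Finally \eqref{eq jacobi} follows from the average of \eqref{eq eta} and its conjugate, together with \eqref{eq finsler}.
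\end{proof}

Let $y$ be a Lipschitz function supported in the interior of $\Gamma$. We multiply \eqref{eq jacobi} and \eqref{eq convex} by $y^2$ and integrate by parts. The results are the stability inequality and a Hardy type inequality,
\begin{equation}\label{eq stab}
\int\big(|A|^2-\tfrac12\cR_0-C\big)y^2\leq\int|\nabla y|^2,\qquad\int wy^2\leq C\int\big(|\nabla y|^2+y^2\big).
\end{equation}

\section{Solution of the Dirichlet problem}\label{sec 4}
In this section we construct an $h$-graph with $\zeta=\psi$ on $\partial V$, for any locally constant function $\psi$. Constants which depend also on a bound for $|\psi|$ are denoted by $C_\psi$.

\subsection{Estimate of the first derivatives}

\begin{lemma}\label{lem barrier}
Let $\Omega\subset\cC\times\R$ be a closed domain with smooth boundary. Suppose that over $V$ both null normals $k$ of $\partial\Omega$ pointing into $\Omega$ satisfy $\theta(k)<-|h\,dz(k)|$. Let $\Gamma$ be a spacelike $4$-manifold over $D(V)\cap\cK$ which satisfies \eqref{eq main} and $J(\Gamma)\cap(\cC\times\R)\subset\Omega$. Then no interior point of $\Gamma$ lies in $J(\partial\Omega)$.
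\end{lemma}
\begin{proof}
Reversing time and the sign of $h$ preserves \eqref{eq hmono} and \eqref{eq main}. So suppose that an interior point $q$ lies in $J^+(p)$, with $p\in\partial\Omega$. No timelike curve joins $\partial\Omega$ to $\Gamma$, since its endpoint could be moved out of $\Omega$.

If $p=q$, then $\Gamma$ touches, from the past side, the null hypersurface generated by the inward future null normal $k$ of $\partial\Omega$. Thus $\theta_\Gamma(k)\leq\theta_{\partial\Omega}(k)$, which contradicts \eqref{eq main}.

If $p\neq q$, we apply (C1). The tangent $k$ of the geodesic points into $\Omega$, for otherwise $I^-(q)$ would contain points of $(\cC\times\R)\setminus\Omega$. The geodesic stays over $\cK$, and $dz(k)$ is constant on it. By Raychaudhuri's equation and \eqref{eq hmono}, the function $\theta-h|dz(k)|$ is nonincreasing along it for each of the two null hypersurfaces. For $\mathcal H_1$ this function is negative at $p$, and for $\mathcal H_2$ it is zero at $q$. Hence $\theta_1<\theta_2$ at the midpoint, a contradiction.
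\end{proof}

\begin{lemma}\label{lem C1}
An $h$-graph with boundary values $\psi$ satisfies $\tau_-<\tau<\tau_+$ and $v+f^{-1}\leq C_\psi$.
\end{lemma}
\begin{proof}
\emph{Step i: height.} Suppose that $\cS$ touches $\{t=\tau_+\}$. At that point its second fundamental form satisfies $K\leq K_+$. Let $\Pi$ be a $3$-plane tangent to $\cS$ on which $d\zeta$ vanishes. Then
\[
0\leq hf=\theta(n)=(1-f^2)\tr_\Pi K+f^2\tr K<0,
\]
which is absurd. The same argument applies to $\tau_-$.

\emph{Step ii: boundary.} Let $d$ be the signed distance from $\partial V$ in $\cC$, positive in $V$. Extend $\psi$ smoothly, so that it is locally constant near $\partial V$. For either sign put $G=\pm\epsilon\sin(z-\psi)-d$. The maximum $G_0$ of $G$ on the compact set $J(\Gamma)\cap(\cC\times\R)\subset V\times\R$ lies in $[0,\epsilon]$.

For a fixed small $\epsilon$, the boundary of $\Omega=\{G\leq G_0\}$ is $C^2$-close to $\partial V\times\R$. So lemma \ref{lem barrier} applies, by definition \ref{def 2.1}.b. The maximum is therefore attained on $\partial\Gamma$, and $G_0=0$. Differentiating this information along $\Gamma$ at a boundary point gives
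\[
\epsilon|\partial_d\zeta|+\sqrt{1+\epsilon^2}\,N|\partial_d\tau|\leq1 .
\]
Hence $v+f^{-1}\leq C$ on $\partial\Gamma$.

\emph{Step iii: interior.} We argue in the spirit of \cite{Ba}. Put $\rho=\alpha/a$ and $\urho=\ual/\ua$. Then
\[
\rho+\urho=2v/f,\qquad\rho\urho=w/f^2,\qquad\rho,\urho\geq c,\qquad\nabla\log\rho=\xi+\eta .
\]
At a point where $\rho\geq\urho$, we have $|\chi'|\leq P$ in the slice frame. There \eqref{eq eta}, \eqref{eq xi} and \eqref{eq op} give
\[
\Delta\log\rho\geq|\chi'|^2-|\chi'e|^2-C\sqrt w|\chi'|-Cw\geq-Cw .
\]
Consider an interior maximum of $\log\max(\rho,\urho)+K_1\Psi+K_2z^2$, with constants $K_1,K_2$. At this point
\[
0\geq-Cw+K_1(w-C)+2K_2(1-f^2).
\]
Choose $K_1$ and then $K_2$ large. It follows that $w\leq C$ and $f^2\geq\frac12$ at the point, so $\rho,\urho\leq C$ there. With step ii we get $v/f\leq C_\psi$ everywhere.
\end{proof}

\subsection{Invertibility of the linearised equation}

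\begin{lemma}\label{lem lin}
At an $h$-graph, the linearisation of \eqref{eq system} with zero Dirichlet data is an isomorphism from $C^{2,1/2}$ to $C^{0,1/2}$.
\end{lemma}
\begin{proof}
The principal part is scalar, so the index is zero. We show that the kernel is trivial. Put $k=L/a$ and $\uk=\uL/\ua$, so that the equations are $\theta(k)=h=\theta(\uk)$. At a solution only the normal part of a variation matters. Write it as $\frac12f^2(p\,\uk-q\,k)$.

The part along $\uk$ changes $\theta(k)-h$ by $\Delta p$ plus terms of lower order in $p$. The part along $k$ keeps $\Gamma$ in the null hypersurface generated by $k$. By Raychaudhuri's equation it contributes $Wq$, where
\[
W=\tfrac12f^2\big(P^2/a^2+\Ric(k,k)+k(h)\big)\geq0 .
\]
The translation $Z$ preserves the equations and has $p=q=-1$. This determines the coefficient of $p$. So an element of the kernel satisfies
\[
\Delta p+b\cdot\nabla p=W(p-q),\qquad\Delta q+\underline b\cdot\nabla q=\underline W(q-p),
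\]
with smooth vector fields $b,\underline b$ and with $\underline W\geq0$.

Suppose that $\mu=\max_\Gamma\max(p,q)$ is positive and is attained by $p$, say. Then $(\Delta+b\cdot\nabla-W)(p-\mu)\geq0$. The strong maximum principle gives $p\equiv\mu$, contrary to the boundary condition. Hence $p,q\leq0$, and in the same way $p,q\geq0$.
\end{proof}

\begin{proposition}\label{pro dirichlet}
For every locally constant $\psi$ there is an $h$-graph with boundary values $\psi$.
\end{proposition}
\begin{proof}
We use the continuity method with boundary values $\lambda\psi$, $\lambda\in[0,1]$. For $\lambda=0$ the pair $\tau=\zeta=0$ is a solution, by the choice of $h$. The set of solvable $\lambda$ is open by lemma \ref{lem lin} and the strict inequalities in lemma \ref{lem C1}. By lemma \ref{lem C1}, the $1$-jets of the solutions stay in a compact subset of the domain of the coefficients of \eqref{eq system}. In appendix \ref{appen} we deduce a bound for the second derivatives. The Schauder estimates then show that the set is closed.
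\end{proof}

\subsection{Flux and volume}
Since $\theta(\nu)=0$, the vector field $f\nabla^{\cS}\zeta$ on $\cS$ is divergence free. Its norm is $|\nabla z|<1$. Let $\Phi(\cY)$ be its outward flux through a union $\cY$ of components of $\partial V$.

\begin{lemma}\label{lem flux}
We have $|\Phi(\cY)|\leq m(\cS,\cY)$. If $s$ is a regular value of $z$ and not a value of $\psi$, then $\int_{\Gamma\cap\{z=s\}}|\nabla z|=\Phi(\{\psi>s\})$. Moreover, with $C$ independent of $\psi$ and $s$,
\[
\int_\Gamma fv\leq C,\qquad\mathrm{Vol}\big(\Gamma\cap\{|z-s|\leq5\}\big)\leq C .
\]
\end{lemma}
\begin{proof}
A cycle homologous to $\cY$ differs from $\cY$ by the boundary of a set of finite perimeter. So the first two statements follow from the divergence theorem. The volume elements satisfy $f\,d\mathrm{vol}_\Gamma=d\mathrm{vol}_\cS$ and $v\,d\mathrm{vol}_\cS=N^{-1}d\mathrm{vol}_{g_\tau}$, which bounds $\int fv$. Finally $1\leq|\nabla z|^2+Cfv$. By the coarea formula, the integral of $|\nabla z|^2$ over $\{|z-s|\leq5\}$ is at most $10|\partial V|$.
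\end{proof}

\section{Estimate of the boost}\label{sec 5}
From now on all constants are independent of $\psi$. Fix $s$ with $|s-\psi|>5$ on $\partial V$, and put
\[
\Gamma(\varrho)=\Gamma\cap\{|z-s|\leq\varrho\}.
\]
Our cutoffs $\varphi$ will be functions of $z$. As $z$ is harmonic, $|\nabla\varphi|+|\Delta\varphi^2|\leq C$. Taking $y=\varphi$ in \eqref{eq stab} gives
\begin{equation}\label{eq L1}
\int_{\Gamma(4)}\big(w+|A|^2\big)\leq C .
\end{equation}
In this section we improve this by a factor $w$.

\subsection{A conserved normalisation of the null normals}
The error $O(w)$ in \eqref{eq xi} is too large for our purpose. It has two sources: the curvature, and the fact that $t$ is not an affine parameter. The curvature term will cancel against the one in \eqref{eq stab}. To remove the other term we replace $\alpha$ by a conserved quantity.

For a future null vector $k$ of $\hat M$, follow the geodesic with velocity $k$ until it meets $\{t=0\}$. Let $\cI(k)$ be the value of $dt$ on its velocity there. The function $\cI$ is smooth, positive and homogeneous of degree one. It is invariant under the geodesic flow and under translations in $z$. Over $\cK$ it is comparable to $dt(k)$.

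\begin{lemma}\label{lem corrected}
The one-form $\tilde\xi=\cD\cI(L)/\cI(L)$ satisfies $\tilde\xi=\chi'e+O(1+|\chi'|/\sqrt w)$ and
\[
\dv\tilde\xi\geq\tfrac12|\chi'|^2-|\chi'e|^2+\tfrac12\chi\cdot\uchi+\tfrac12\cR_0-C\sqrt w-C|\chi'|^2/\sqrt w .
\]
\end{lemma}
\begin{proof}
Let $k$ be null with $dt(k)=1$. The horizontal derivative of $\log\cI$ at $k$ is a covector $\mathsf p$. It satisfies $\mathsf p(k)=0$, by the invariance under the geodesic flow. The vertical derivative is a linear form on $k^\perp$ with value $1$ on $k$. We write it as the restriction of $dt+\mathsf q$, where $\mathsf q(k)=\mathsf q(\partial_t)=0$. Both $\mathsf p$ and $\mathsf q$ are smooth functions of $k$, which ranges over a compact set up to translations in $z$.

Take $k=\hat L$, and put $S=\chi/\alpha=\chi'/\sqrt w$. The components $\mathsf p_i=\mathsf p(\bar e_i)$ and $\mathsf q_i=\mathsf q(\bar e_i)$ of the restrictions to $\Gamma$ are bounded, and
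\[
\tilde\xi_i=\mathsf p_i+S_{ij}(t_j+\mathsf q_j).
\]
This proves the first claim.

We have $D_i\hat L=S_{ij}\bar e_j-D^2t(e_i,\hat L)\hat L$, so $|D_i\mathsf q|_E\leq C(\sqrt w+|S|)$. Since $\mathsf q(\hat L)=0$, it follows from \eqref{eq size} that
\[
\nabla_i\mathsf q_j=(D_i\mathsf q)(\bar e_j)-t_j\,\mathsf q(D_i\hat L)+\tfrac12wS_{ij}\,\mathsf q(\hat\uL-\hat L)=O\big(\sqrt w(1+|S|)\big).
\]
The same holds for $\mathsf p$. Write $\equiv$ for equality up to $O(\sqrt w(1+|S|^2))$. We have
\[
\nabla_iS_{ij}=\alpha^{-1}\big(\cD_j\tr\chi+\cR(e_j)\big)-S_{ij}\xi_i .
\]
By \eqref{eq T}, \eqref{eq codazzi} and \eqref{eq alpha}, therefore,
\[
\dv\tilde\xi\equiv S\cdot\nabla^2t-S(\xi,\nabla t)+\alpha^{-1}\cR(\nabla t).
\]
Put $\kappa=D^2t(\hat L,\hat L)$. Since $e_i=\bar e_i+t_i\hat L$,
\[
D^2t(e_i,e_j)=\kappa t_it_j+O(\sqrt w),\qquad\xi_i=S_{ij}t_j+\kappa t_i+O(1).
\]
The two terms with $\kappa$ cancel, and by \eqref{eq hess}
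\[
S\cdot\nabla^2t-S(\xi,\nabla t)\equiv\tfrac12|\chi'|^2+\tfrac12\chi\cdot\uchi-|\chi'e|^2 .
\]
Finally, by \eqref{eq grad},
\[
\alpha^{-1}\cR(\nabla t)=\sum_ig\big(R(e_i,Dt)\hat L,\bar e_i\big)+\tfrac12w\,\Ric(\hat L,\hat L)+\tfrac12\cR_0 .
\]
The first term is $O(\sqrt w)$. The second is at least $-C$, by \eqref{eq finsler} and \eqref{eq size}.
\end{proof}

\subsection{The integral estimate}

\begin{proposition}\label{pro w}
We have $\int_{\Gamma(3)}(w^2+w\,\Xi)\leq C$. In particular, with $P,\uP$ taken in the slice frame,
\[
\int_{\Gamma(3)}\big(E^2+wP^2+w\uP^2\big)\leq C .
\]
\end{proposition}
\begin{proof}
Put $u=(\cI(L)\cI(\uL))^{1/2}$, which is comparable to $\sqrt w$. The logarithmic gradients of $\sqrt w$ and $u$ are the averages of $\xi$ and $\tilde\xi$ with their conjugates. Both have the main part $B'e$. By \eqref{eq xi} and lemma \ref{lem corrected}, the main quadratic part of both $\Delta\sqrt w/\sqrt w$ and $\Delta u/u$ is
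\[
\tfrac14|\chi'+\uchi'|^2-\tfrac12|\chi'e|^2-\tfrac12|\uchi'e|^2+|B'e|^2=|B'|^2-|A'e|^2\geq\tfrac15\Xi-|A|^2-C .
\]
Here we used \eqref{eq Xi} and \eqref{eq op}. Including the errors, we get
\begin{align}
\Delta\sqrt w&\geq\sqrt w\,\big(\tfrac16\Xi-|A|^2-Cw\big),\label{eq u0}\\
\Delta u&\geq u\,\big(\tfrac15\Xi-|A|^2+\tfrac12\cR_0-C\sqrt w-C\,\Xi/\sqrt w\big).\label{eq u1}
\end{align}

Let $\varphi$ be supported in $\Gamma(4)$ and equal to $1$ on $\Gamma(3)$. Insert $y=\varphi u$ in the stability inequality, and use
\[
\int|\nabla(\varphi u)|^2=\int\big(u^2|\nabla\varphi|^2-\varphi^2u\Delta u\big).
\]
By \eqref{eq u1} the terms $|A|^2$ and $\cR_0$ cancel. With \eqref{eq L1} there remains
\[
\int\varphi^2w\,\Xi\leq C+C\int\varphi^2\big(w^{3/2}+\sqrt w\,\Xi\big).
\]
Integrating \eqref{eq u0} against $\varphi^2$ gives
\[
\int\varphi^2\sqrt w\,\Xi\leq C+C\int\varphi^2\big(w^{3/2}+\sqrt w|A|^2\big).
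\]
Since $\sqrt w|A|^2\leq\epsilon w\,\Xi+\epsilon^{-1}|A|^2$, we conclude that $\int\varphi^2w\,\Xi\leq C+C\int\varphi^2w^{3/2}$.

Now $|\nabla u|^2\leq Cw(\Xi+1)$. The second inequality in \eqref{eq stab}, again with $y=\varphi u$, yields
\[
\int\varphi^2w^2\leq C+C\int\varphi^2w\,\Xi\leq C+C\int\varphi^2w^{3/2}.
\]
Young's inequality and the volume bound prove the first claim. The second follows from $\ual P=\sqrt w|\chi'|$ and \eqref{eq Xi}.
\end{proof}

\section{Estimate of the null second fundamental forms}\label{sec 6}
In this section we estimate the remaining part $P\uP$ of $\Theta$. The source term of the Codazzi equation is proportional to $\alpha$, and we have no bound for $\alpha$ in the slice frame. So we work only where $P$ exceeds $\alpha$, with
\[
U=(P-\alpha)_+,\qquad Q=\max(P,\alpha)=U+\alpha .
\]

\subsection{A Simons inequality for one null direction}

\begin{lemma}\label{lem simons}
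In any null frame, on the set $\{U>0\}$,
\begin{equation}\label{eq simons}
\cD^2U\geq\frac{|\cD P|^2}{3P}+(\chi\cdot\uchi)\,U-CEP .
\end{equation}
On all of $\Gamma$ we have $|\cD\alpha|\leq C\sqrt w\,Q$, and $\cD^2Q\geq-C\Theta Q$ in the weak sense.
\end{lemma}
\begin{proof}
By \eqref{eq hess} and \eqref{eq size}, $|\nabla^2h|+|\nabla^2z|\leq CE$. Hence $\cD_i\cD_j\tr\chi=O(|\cD\chi|+EQ)$. Commuting derivatives in \eqref{eq codazzi} and using \eqref{eq T}, we find
\[
\chi\cdot\cD^2\chi=\chi_{ij}[\cD_k,\cD_i]\chi_{kj}+O\big(P|\cD\chi|+EPQ\big).
\]
The normal curvature $d\omega$ drops out of the commutator term, since it is contracted with the symmetric tensor $\chi^2$.

Diagonalise $\chi$ with eigenvalues $\lambda_i$, and put $\mu_i=\uchi_{ii}$. By the Gauss equation, the sectional curvatures of $\Gamma$ are $K_{ij}=-\frac12(\lambda_i\mu_j+\lambda_j\mu_i)+O(w)$ for $i\neq j$. So the commutator term equals
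\[
\tfrac12\sum_{i,j}K_{ij}(\lambda_i-\lambda_j)^2=(\chi\cdot\uchi)P^2-\tfrac12\tr\uchi\,\tr\chi^3-\tfrac12\tr\chi\,\tr(\chi^2\uchi)+O(wP^2).
\]
The two trace terms are $O(EP^2)$.

Suppose now that $P\geq\alpha$. By \eqref{eq codazzi}, $\cD\chi$ differs by $O(\sqrt wP)$ from a totally symmetric trace-free tensor $Y$. As in \cite{SSY}, $Y_{kkk}^2\leq3\sum_{i\neq k}Y_{iik}^2$ implies $\sum_{i,k}Y_{iik}^2\leq\frac23|Y|^2$. Thus $|\cD P|\leq\sqrt{2/3}\,|\cD\chi|+C\sqrt wP$. From $P\cD^2P=\chi\cdot\cD^2\chi+|\cD\chi|^2-|\cD P|^2$ we obtain
\[
\cD^2P\geq\frac{|\cD P|^2}{3P}+(\chi\cdot\uchi)P-CEP .
\]
By \eqref{eq alpha}, $|\cD\alpha|\leq C\sqrt wQ$ and $|\cD^2\alpha|+\alpha|\chi\cdot\uchi|\leq CEQ$ everywhere. This gives \eqref{eq simons}. The last claim follows, since the maximum of two subsolutions is a weak subsolution.
\end{proof}

\subsection{The integral estimate}

\begin{proposition}\label{pro Theta}
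We have $\int_{\Gamma(2)}\Theta^2\leq C$.
\end{proposition}
\begin{proof}
We use the slice frame, and a cutoff $\varphi$ supported in $\Gamma(3)$ and equal to $1$ on $\Gamma(2)$. Put
\[
G=f\nabla(U/f)=\cD U+U\eta,\qquad F=U\cD U-U^2\nabla\log f=UG-U^2\omega .
\]
The vector field $F$ is Lipschitz, and
\[
\dv F=U\cD^2U+|G|^2-U^2\big(\Delta f/f+|\omega|^2\big).
\]
We insert \eqref{eq jacobi} and \eqref{eq simons}. Since $\chi\cdot\uchi+|A|^2=|B|^2$,
\begin{equation}\label{eq divF}
\dv F\geq\mathcal G+hU^2\omega\cdot\nabla z-CEPU,\qquad\mathcal G:=|G|^2+\frac{U}{3P}|\cD P|^2+|B|^2U^2 .
\end{equation}

Integrate \eqref{eq divF} against $\varphi^2$. The terms containing $\omega$ add up to $\int U^2\omega\cdot Y$, where $Y=\nabla\varphi^2-\varphi^2h\nabla z$. This field satisfies $|Y|\leq C\varphi$ and $|\dv Y|\leq C\sqrt w$. We write $U^2\omega=\frac12\nabla U^2-U\cD U$ and integrate the first part by parts. Thus
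\[
\int\varphi^2\mathcal G\leq C\int_{\Gamma(3)}\Big(\varphi U|G|+\varphi U|\cD P|+\sqrt wP^2+\varphi^2EPU\Big).
\]
By the Cauchy--Schwarz inequality and proposition \ref{pro w}, for each $\epsilon>0$,
\[
\int\varphi^2\mathcal G\leq C_\epsilon+\epsilon\int\varphi^2P^2U^2 .
\]
From $P\leq\uP+2|B|$ we get $P^2\leq2P\uP+4|B|^2$, and then $P^2U^2\leq8|B|^2U^2+4(P\uP)^2$. We absorb the term with $B$ and add the conjugate estimate. After renaming $\epsilon$,
\begin{equation}\label{eq Gbound}
\int\varphi^2(\mathcal G+\underline{\mathcal G})\leq C_\epsilon+\epsilon\int\varphi^2(P\uP)^2 .
\end{equation}

It remains to control $A$. Put $y=\min\{(P-2\alpha)_+,(\uP-2\ual)_+\}$. Where $y>0$ we have $U\geq P/2$ and $\uU\geq\uP/2$. Moreover $2y|\omega|\leq U|\eta|+\uU|\ueta|$ and $U\eta=G-\cD U$. Hence, almost everywhere,
\[
|\nabla y|^2\leq C\big(\mathcal G+\underline{\mathcal G}+wP^2+w\uP^2\big).
\]
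The stability inequality for $\varphi y$, together with $|B|^2y^2\leq\mathcal G$ and proposition \ref{pro w}, gives
\[
\int\varphi^2(P^2+\uP^2)y^2\leq C+C\int\varphi^2(\mathcal G+\underline{\mathcal G}).
\]
If $P\geq4\alpha$ and $\uP\geq4\ual$, then $(P\uP)^2\leq4(P^2+\uP^2)y^2$. Otherwise $P\uP\leq4E$. So $\int\varphi^2(P\uP)^2$ is bounded by a right hand side of the same form. Taking $\epsilon$ small in \eqref{eq Gbound} finishes the proof.
\end{proof}

\section{Pointwise estimate}\label{sec 7}
The function $\Theta$ is comparable to the product of the subsolutions $Q$ and $\uQ$. Such a product need not satisfy a mean value inequality. In this section we use the positive functions $a,\ua$ to find a local null frame in which both factors are bounded.

\begin{lemma}\label{lem eps}
There is a constant $\epsilon_0>0$ with the following property. Suppose that $\Theta(x)=r^{-2}$, that the intrinsic ball $B_r(x)$ does not meet $\partial\Gamma$, and that $\Theta\leq4r^{-2}$ on it. Then $\int_{B_r(x)}\Theta^2\geq\epsilon_0$.
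\end{lemma}
\begin{proof}
Note that $r\leq C$. Multiply the metric of $\Gamma$ by $r^{-2}$, and $P,\uP,\alpha,\ual$ by $r$. The integral does not change, since $\Gamma$ has dimension four. Now $\Theta(x)=1$ and $\Theta\leq4$.

By the Gauss and Ricci equations and \eqref{eq boost}, the curvature of $\Gamma$ and $d\omega$ are bounded. Pull everything back by the exponential map at $x$ to a ball $B_{4\varrho_0}$ of fixed small radius, on which the metric is uniformly equivalent to the Euclidean one. Choose a null frame on this ball with $\omega=0$ in the radial direction. Then $|\omega|\leq C$. By lemma \ref{lem simons} and \eqref{eq eta},
\begin{equation}\label{eq local}
\begin{gathered}
\cD^2Q\geq-CQ,\qquad|\nabla\alpha|\leq CQ,\\
\cD^2a\leq C(|\cD a|+a),\qquad\dv\eta\geq\tfrac12|\eta|^2+\frac{\ua}{2a}P^2-C,
\end{gathered}
\end{equation}
and likewise for the conjugates. The operator $\cD^2$ has divergence form with bounded coefficients. So the local maximum principle and the weak Harnack inequality \cite[section 8.6]{GT} apply, and we use them with exponent $1$. Constant boosts of the frame preserve \eqref{eq local}. Below, $\av_\varrho$ denotes the average over $B_\varrho$.

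\emph{Step i: a frame in which $Q$ and $\uQ$ are bounded.} By a constant boost we arrange that $a$ and $\ua$ have the same infimum on $B_{\varrho_0}$. The weak Harnack inequality then gives $\int_{B_{\varrho_0}}a/\ua\leq C$. The last inequality in \eqref{eq local}, tested with the square of a cutoff, gives $\int_{B_{\varrho_0}}P^2\ua/a\leq C$. Hence $\int_{B_{\varrho_0}}P\leq C$.

For $2\varrho\leq\varrho_0$ we have $\sup_{B_\varrho}Q\leq C\av_{2\varrho}Q$. The Poincar\'e inequality and $|\nabla\alpha|\leq CQ$ then give
\[
\av_{2\varrho}Q\leq\av_{2\varrho}P+\av_{2\varrho}\alpha\leq C\varrho^{-4}+\inf_{B_\varrho}\alpha+C\varrho\,\av_{2\varrho}Q .
\]
Fix $\varrho=\varrho_1$ so small that the last term can be absorbed. On $B_{\varrho_1}$ we obtain
\[
\sup Q\leq C(1+\inf\alpha),\qquad\sup\uQ\leq C(1+\inf\ual).
\]
If $\inf\alpha\geq1$, then $\sup Q\cdot\sup\uQ\leq C\sup(\alpha\uQ)\leq C$, because $\alpha\uQ\leq\Theta$. The same holds if $\inf\ual\geq1$. In the remaining case both suprema are bounded. So after another constant boost, $Q,\uQ\leq C$ on $B_{\varrho_1}$. At the centre $Q\uQ\geq\Theta/4=1/4$, and hence $Q,\uQ\geq c$ there.

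\emph{Step ii: the exponential map is injective on a ball of fixed radius $\varrho_2$.} For this step we return to the original scale. If the claim fails, there is a geodesic loop $\sigma$ of $\Gamma$ at $x$, of length at most $2\varrho_2r$. Let $\lambda$ be its arc length. Along its lift take the orthonormal frame made of $\frac12(L\pm\uL)$ and of $\nabla$-parallel vectors $e_i$ with $e_1=\dot\sigma$. By step i, the $E$-norms of this frame and its connection coefficients are $O(1/r)$. In particular $\sigma$ has $E$-length $O(\varrho_2)$, and lies in a convex neighbourhood in $\hat M$.

Let $Y(\lambda)$ be the final velocity of the short geodesic $[0,1]\to\hat M$ from $x$ to $\sigma(\lambda)$, and let $\mathsf y(\lambda)\in\R^6$ be its components in the frame. Transport the frame along this geodesic. Its $E$-norms remain $O(1/r)$, so by \eqref{eq boost} the coefficient matrix of the Jacobi equation is $O(|\mathsf y|^2/r^2)$. Now $D_{\dot\sigma}Y$ is the final derivative of the Jacobi field with boundary values $0$ and $e_1$. Therefore, as long as $|\mathsf y|/r$ is small,
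\[
\dot{\mathsf y}=(1,0,\dots,0)+O(|\mathsf y|/r),\qquad\mathsf y(0)=0 .
\]
For small $\varrho_2$ this shows that $\mathsf y(\lambda)\neq0$ for $\lambda>0$. So $\sigma$ cannot return to $x$.

\emph{Step iii: the lower bound.} Put $\mathsf M(\varrho)=\sup_{B_\varrho}Q$. For $4\varrho\leq\varrho_2$, the weak Harnack inequality gives
\[
\av_{2\varrho}\big(\mathsf M(4\varrho)-Q\big)\leq C\big(\mathsf M(4\varrho)-\mathsf M(\varrho)+\varrho^{1/2}\big),
\]
and likewise for $\uQ$. The right hand sides have a bounded sum over the radii $\varrho=4^{-k}\varrho_2$, $k\geq1$. Thus both are below any prescribed threshold at a common radius, with $k$ bounded in terms of the threshold. Since $Q(x),\uQ(x)\geq c$, we find $\varrho\geq c$ such that $Q\geq Q(x)/2$ and $\uQ\geq\uQ(x)/2$ hold together on half of $B_{2\varrho}$. On this set $\Theta\geq1/16$. By step ii the ball is embedded in $\Gamma$, and the lemma follows.
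\end{proof}

\begin{proposition}\label{pro pointwise}
There is a constant $d>0$ such that, for some $s'\in[s-1,s+1]$, we have $\Theta\leq C$ on $\Gamma\cap\{|z-s'|\leq d\}$. On $\Gamma\cap\{|z-s'|\leq d/2\}$, the tangent planes are uniformly spacelike, and the second fundamental form for the metric $|\cdot|_E$ is uniformly bounded together with each of its derivatives.
\end{proposition}
\begin{proof}
By proposition \ref{pro Theta} and the pigeonhole principle, for a fixed small $d$ there is $s'$ such that $\int\Theta^2<\epsilon_0$ on $\{|z-s'|\leq2d\}$. Let $x$ maximise $(2d-|z-s'|)^2\Theta$ on this compact set. If the maximum exceeded $4$, then lemma \ref{lem eps} would apply at $x$ to a ball inside the set, because $|\nabla z|\leq1$. Hence $\Theta\leq4d^{-2}$ where $|z-s'|\leq d$.

This bounds $w$ and $|(D_ie_j)^\perp|_E\leq CE$. So on balls of a fixed radius, $\Gamma$ is a uniformly spacelike graph with bounded $C^2$ norm. Its mean curvature vector $\frac h2(a\uL+\ua L)$ is a smooth function of the point and the oriented tangent plane. The graph therefore solves a uniformly elliptic system of the form \eqref{eq system}, and the Schauder estimates give the rest.
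\end{proof}

\section{Construction of extremal surfaces}\label{sec 8}
In this section we let the boundary values move apart, and prove the main theorem.

\subsection{Convergence of level sets}
Let $\psi$ be an integer valued locally constant function on $\partial V$. Let $i$ be an integer such that $\cY=\{\psi>i\}$ is neither empty nor all of $\partial V$. For $j\in\mathbb N$, let $\Gamma_j$ be an $h$-graph with boundary values $j\psi$. Denote its slice by $\cS_j=\{t=\tau_j\}$ and its flux by $\Phi_j$.

The functions $\tau_j$ are uniformly Lipschitz. Along a subsequence they converge uniformly, and the limit has an achronal graph $\cS_\infty\subset D(V)$.

\begin{lemma}\label{lem limit}
After passing to a further subsequence, there are a closed $3$-manifold $\Sigma$ and embeddings $X_j:\Sigma\to\cS_j$, homologous to $\cY$, which converge smoothly to a spacelike extremal immersion $X:\Sigma\to\cS_\infty$. Its area satisfies
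\begin{equation}\label{eq area}
|X|=\lim\Phi_j(\cY)\leq\Mm(\cY).
\end{equation}
Every Lipschitz cycle in $\cS_\infty$ homologous to $\cY$ modulo $2$ has area at least $|X|$.
\end{lemma}
\begin{proof}
By lemma \ref{lem flux}, for large $j$ there is an interval $[s-5,s+5]\subset(ij,(i+1)j)$ for which $\int_{\Gamma_j(5)}fv\leq C/j$. Let $s_j$ be the corresponding level $s'$ in proposition \ref{pro pointwise}.

We have $|Z^\perp|_E\leq Cfv$, and the derivatives of $Z^\perp$ are bounded near the level $s_j$. By interpolation, $Z^\perp\to0$ there with all derivatives. Thus $\nabla z-Z\to0$ smoothly, and the mean curvature vector of $\Gamma_j$ tends to zero. It follows that the level sets $\Gamma_j\cap\{z=s_j\}$ are regular. Viewed in $M$, they are uniformly spacelike with uniform bounds on all derivatives, and their mean curvature vectors tend to zero. By lemma \ref{lem flux}, their areas are $\Phi_j(\cY)+o(1)$, and $\Phi_j(\cY)\leq m(\cS_j,\cY)\leq|\cY|$.

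Closed immersed manifolds with such bounds in a compact region converge smoothly, after reparameterisation and passage to a subsequence \cite{Br}. This gives $X$ and \eqref{eq area}.

Finally, fix a Lipschitz cycle in $V$ homologous to $\cY$. Its lift to $\cS_j$ has area at least $\Phi_j(\cY)$. The area element of the lift has the form $(G_j-q_j(d\tau_j))^{1/2}$. Here the functions $G_j$ and the nonnegative quadratic forms $q_j$ converge uniformly, and $d\tau_j$ converges weakly on each simplex. By concavity the area is upper semicontinuous, which proves the last claim.
\end{proof}

\subsection{The limit is embedded and acausal}

\begin{lemma}\label{lem acausal}
If $x\neq x'$, then $X(x')\notin J^+(X(x))$. Moreover $X(\Sigma)\cap J(\partial V)=\emptyset$.
\end{lemma}
\begin{proof}
The second claim is lemma \ref{lem barrier}, applied locally to the cylinder over $X$ with $\Omega=V\times\R$.

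Suppose that the first claim fails. We shall find disjoint closed balls $\mathcal B\ni x$ and $\mathcal B'\ni x'$ in $\Sigma$, and a diffeomorphism $\iota:\mathcal B\to\mathcal B'$, with the following property. The points $X(y)$ and $X(\iota(y))$ are joined in $\cS_\infty$ by a constant or null segment which depends smoothly on $y$.

First let $X(x)=X(x')$. The map $\pi X$ is an immersion into $\cC$ and a smooth limit of embeddings. So its two sheets are tangent and ordered. Write the sheets of $X$ as graphs over a common coordinate $3$-plane. Let $\delta=(\delta_0,\delta_1)$ be their difference, with $\delta_0$ the difference of the values of $t$. We may assume $\delta_1\geq0$. As both sheets are extremal and lie in the Lipschitz graph $\cS_\infty$,
\[
|\gamma^{ij}\partial_i\partial_j\delta|\leq C(|\delta|+|\partial\delta|),\qquad|\delta_0|\leq C\delta_1 .
\]
If $\delta$ vanished to finite order at the common point, its leading Taylor polynomial would be harmonic for the metric at that point. The second component of this polynomial is nonnegative, hence zero, and then so is the first. Thus $\delta$ vanishes to infinite order. By unique continuation \cite{Ar} the two sheets coincide, which gives $\iota$.

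Now let $X(x)\neq X(x')$. Since $\cS_\infty$ is achronal, (C1) applies to the two sheets. Raychaudhuri's equation gives $\theta_1\leq0\leq\theta_2$, so $\mathcal H_1=\mathcal H_2$ near the midpoint by (C2). The common generators define $\iota$. They lie in $\cS_\infty$, because their endpoints do and the graph is achronal.

In either case, remove $X(\mathcal B)$ and $X(\mathcal B')$ from the cycle $X$, and add the segments over $\partial\mathcal B$. This preserves the homology class modulo $2$. The added part is ruled by constant or null curves, so it has zero area. The area has strictly decreased, in contradiction with lemma \ref{lem limit}.
\end{proof}

\subsection{The main theorem}
We can now collect the results.

\begin{theorem}\label{thm main}
Let $V$ be an admissible domain in a five-dimensional globally hyperbolic spacetime, and let $\cY$ be a nonempty proper union of components of $\partial V$. Then there is a smooth, closed, embedded, acausal extremal surface $\Sigma$ homologous to $\cY$, with the following properties.
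\begin{enumerate}[label=\alph*.]
\item $|\Sigma|=\Mm(\cY)$.
\item $\Sigma$ has the least area among all extremal surfaces homologous to $\cY$.
\item $\Sigma$ lies in an achronal Lipschitz hypersurface with boundary $\partial V$, in which it minimises the area in its homology class modulo $2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take for $\psi$ the indicator function of $\cY$. By lemma \ref{lem acausal}, the immersion $X$ of lemma \ref{lem limit} is an embedding, and we identify $\Sigma$ with its image. The union $\Sigma\cup\partial V$ is a compact acausal spacelike submanifold. Every such submanifold, connected or not, lies in a smooth spacelike Cauchy hypersurface \cite[theorem 1.1 and the remark after its proof]{BS}. The part of this hypersurface over $V$ is a slice containing $\Sigma$ in its interior.

Since $\pi X$ is homotopic in $V$ to $\pi X_j$ for large $j$, the surface $\Sigma\cup\cY$ bounds a region of this slice. So $\Sigma$ is homologous to $\cY$. Now \eqref{eq area} and lemma \ref{lem focus} give a.\ and b. Property c.\ is part of lemma \ref{lem limit}.
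\end{proof}

\section{Strong subadditivity of the least extremal area}\label{sec 9}
The maximin construction was introduced in \cite{Wa} in order to derive strong subadditivity. In this section we obtain that inequality in our setting, with no assumption on the regularity or stability of maximin surfaces. The argument with fluxes is the one used in the static case by Freedman and Headrick \cite{FH}.

Let $\mathsf A(\cY)$ be the least area of an extremal surface homologous to $\cY$, with $\mathsf A(\emptyset)=\mathsf A(\partial V)=0$. By theorem \ref{thm main} it is well defined and equals $\Mm(\cY)$.

\begin{corollary}
If $\cY_1,\cY_2,\cY_3$ are disjoint unions of components of $\partial V$, then
\[
\mathsf A(\cY_2)+\mathsf A(\cY_1\cup\cY_2\cup\cY_3)\leq\mathsf A(\cY_1\cup\cY_2)+\mathsf A(\cY_2\cup\cY_3).
\]
\end{corollary}
\begin{proof}
Let $\psi$ be $2$ on $\cY_2$, $1$ on $\cY_1\cup\cY_3$, and $0$ elsewhere. Apply section \ref{sec 8} with $i=0$ and then with $i=1$. Along a common subsequence, $\Phi_j(\cY)\to\mathsf A(\cY)$ both for $\cY=\cY_2$ and for $\cY=\cY_1\cup\cY_2\cup\cY_3$. If one of these sets is empty or all of $\partial V$, this holds trivially. Since the flux is additive, lemma \ref{lem flux} gives
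\begin{align*}
\Phi_j(\cY_2)+\Phi_j(\cY_1\cup\cY_2\cup\cY_3)&=\Phi_j(\cY_1\cup\cY_2)+\Phi_j(\cY_2\cup\cY_3)\\
&\leq\Mm(\cY_1\cup\cY_2)+\Mm(\cY_2\cup\cY_3).
\end{align*}
Let $j\to\infty$.
\end{proof}

\appendix
\section{The second derivative estimate in proposition \ref{pro dirichlet}}\label{appen}
We first prove a Liouville theorem.

\begin{lemma}\label{lem liouville}
Let $\Gamma\subset\R^{5,1}$ be an entire graph over $\R^4$ with vanishing mean curvature vector. Suppose that its gradient is bounded, that its induced metric is uniformly equivalent to the Euclidean one, and that $g(Z^\perp,Z^\perp)$ has a positive lower bound. Then $\Gamma$ is a plane.
\end{lemma}
\begin{proof}
For a constant vector $Y$ put $q_x(Y)=g(Y^\perp,Y^\perp)$, evaluated at $x\in\Gamma$. These quadratic forms are uniformly bounded. So the set $\mathcal U=\{Y:\inf_xq_x(Y)>0\}$ is open, and it contains $Z$.

For $Y\in\mathcal U$ write $Y^\perp=\sqrt{q_x(Y)}\,\nu_Y$. Let $A_Y$ be the second fundamental form and $\omega_Y$ the normal connection form of $\nu_Y$. The $\nu_Y$-component of the Jacobi equation for $Y^\perp$ is
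\[
\Delta\sqrt{q(Y)}=-\big(|A_Y|^2+|\omega_Y|^2\big)\sqrt{q(Y)}\leq0 .
\]
By the weak Harnack inequality, the averages of $q_x(Y)-\inf q(Y)$ over large balls tend to zero. As $\mathcal U$ is open, the forms $q_x$ converge in mean to a form $q_\infty$. This is the form of some limit $\Pi$ of normal planes, and
\[
q_x(Y)\geq q_\infty(Y)\quad\text{for all $x\in\Gamma$ and $Y\in\mathcal U$}.
\]

It follows that $\mathcal U$ is both open and closed in $\{q_\infty>0\}$. Let $Y_0$ be the orthogonal projection of $Z$ to $\Pi$. The form $q_\infty$ is constant on the segment from $Z$ to $Y_0$, so $Y_0\in\mathcal U$. Then $q_x(Y_0)\geq g(Y_0,Y_0)$, which forces $Y_0$ to be everywhere normal.

For any $Y\in\Pi$ and small $\epsilon\neq0$, the vector $Y_0+\epsilon Y$ lies in $\Pi\cap\mathcal U$. By the same argument it is everywhere normal. Hence the normal plane is constant.
\end{proof}

Now suppose that the maxima $\lambda_k$ of $|\partial^2(\tau_k,\zeta_k)|$, in a fixed finite atlas of $V$, tend to infinity along a sequence of solutions in the proof of proposition \ref{pro dirichlet}. Dilate by the factor $\lambda_k$ about maximum points. The rescaled solutions have bounded first and second derivatives, so the coefficients of \eqref{eq system} are uniformly Lipschitz.

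By the interior and boundary Schauder estimates, a subsequence converges in $C^2_{\mathrm{loc}}$. The limit is a graph with vanishing mean curvature vector in $\R^{5,1}$, over $\R^4$ or over a half space. It satisfies the bounds of lemma \ref{lem C1} and is not affine. Over $\R^4$ this contradicts lemma \ref{lem liouville}.

Over a half space $\{x_4\geq0\}$, each component $u$ of the limit vanishes on the boundary after subtracting a constant. It is Lipschitz and solves the uniformly elliptic equation $\gamma^{ij}\partial_i\partial_ju=0$. By Krylov's boundary estimate \cite[theorem 9.31]{GT}, the oscillation of $u/x_4$ on a half ball of radius $\varrho$ is at most $C(\varrho/\varrho')^\beta$ times its oscillation on the half ball of radius $\varrho'>\varrho$, for some $\beta>0$. Since $u/x_4$ is bounded, letting $\varrho'\to\infty$ shows that $u$ is linear. This is again a contradiction, and the second derivatives are bounded.

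\end{document}
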